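# Preparing quantum thermal states throughout the infinite-temperature phase

Claude

*Autonomous unpublished manuscript*

## Abstract

Putterman, Zlokapa and Cotler showed that Gibbs states of Pauli Hamiltonians with locality $k$ and local strength $s$ can be prepared efficiently for $\beta\lesssim 1/(sk)$, where they are separable. They also showed that the infinite-temperature phase extends much further, to $\beta_{\rm phase}=\Theta(1/\max\{s,\sqrt{sk}\})$, and left open whether the states in between can be prepared. We show that a quantum computer can prepare them.

- Annealed quantum Glauber dynamics prepares the Gibbs state to error $\epsilon$ in $O(n/\epsilon^2)$ sweeps whenever $\beta\le 1/(18\max\{s,\sqrt{sk}\})$. This improves the preparation threshold by a factor of order $\min\{k,\sqrt{sk}\}$, and it is optimal up to a constant unless $\mathsf{NP}\subseteq\mathsf{BQP}$.
- For arbitrary $k$-local terms of operator-norm strength $s$, the same dynamics succeeds for $\beta\le1/(18sk)$. The previous all-to-all threshold was exponentially small in $k$.
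- For finite-range interactions, correlations between arbitrary regions decay exponentially in trace norm, at temperatures that do not depend on the size of the regions.

The proofs use no spectral gap. We write the temperature derivative of the Gibbs state as a sum of single-qubit currents, and bound each current in a $\chi^2$ norm by a five-replica cluster expansion.

## 1 Introduction

A system cooled slowly from infinite temperature should stay in equilibrium until it meets a phase transition. This suggests that every Gibbs state in the infinite-temperature phase can be prepared by simulating the cooling. For general few-body Pauli Hamiltonians, the known algorithms stop well short of that point.

Let $H=\sum_{a\in\mathcal A}c_aP_a$ be a sum of distinct Pauli strings of weight at most $k$ on $n$ qubits. Assume $|c_a|\le1$, and that the terms acting on any one qubit have total strength at most $s$. Putterman, Zlokapa and Cotler [PZC26] identified three scales for this family.

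| Property | Scale of $\beta$ |
|---|---|
| Separability and classical preparation | $1/(sk)$ |
| Zero-freeness after pinning qubits | $\log(k)/(sk)$ |
| Zero-freeness of the partition function | $1/\max\{s,\sqrt{sk}\}$ |

Their algorithm outputs product states, so it cannot pass the first scale. They asked whether a quantum computer can reach the third, and raised the possibility that quantum Glauber dynamics stalls at the second. We show that annealing reaches the third. As in [PZC26], "throughout the phase" means up to a universal constant in $\beta$.

### 1.1 Quantumly easy Gibbs states

**Theorem (Preparation threshold, informal).** *The Gibbs state of every Hamiltonian above can be prepared in quantum polynomial time for $\beta\le1/(18\max\{s,\sqrt{sk}\})$. For large $s$ and $k$, preparation is $\mathsf{NP}$-hard at a constant multiple of this inverse temperature.*

The algorithm runs the Lindbladian of Chen, Kastoryano and Gilyén [CKG23], with single-qubit jumps, while increasing $\beta$ linearly. Since $1/18>3/(20e)$, it covers every real temperature in the zero-free disk proved in [PZC26]. The exponent of its running time is independent of $s$ and $k$.

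### 1.2 Decay of correlations

The correlation bound of [PZC26] for regions $X,Y$ has a prefactor $2^{|X|+|Y|}$. It also requires $\beta\lesssim1/\sqrt{s(|X|+|Y|)}$, so it does not apply to large regions at a fixed temperature.

**Theorem (Uniform decay of correlations, informal).** *For finite-range Hamiltonians and $\beta<1/(18\max\{s,\sqrt{sk}\})$, the state on any two regions is within $O(|X|+|Y|)\,e^{-\mathrm{dist}(X,Y)/\xi}$ of the product of its marginals.*

### 1.3 Related work and open questions

**Preparation at high temperature.** Classical preparation by product states began with [BLMT24] and reached $1/(sk)$ in [PZC26]. Kiani [Kia26] then found the sharp separability threshold in terms of the overlap degree. Quantum Gibbs samplers mix rapidly at high temperature under assumptions on geometry or degree [RFA24, BLMT25]. For all-to-all interactions, Bergamaschi [Ber26] proves a spectral gap at a threshold exponentially small in $k$. Bertoni and De Palma [BD26] prove rapid mixing for two-body terms. These mixing results allow any initial state, whereas ours uses an annealing schedule.

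**The square-root scale.** The partition function can be approximated classically at this scale [PZC26, FA26]. The closest preparation result is that of Hastings and Schmidhuber [HS26]. Their protocol reaches $\beta$ of order $1/\sqrt d$, for a degree parameter $d$, on the special class of redundancy-free Hamiltonians. We allow arbitrary multiplicative relations among the terms, such as those produced by a cycle in an Ising model.

**Sources of the ideas.** Bounding an annealing error by the transport cost of the path is due to Guo, Tao and Chen for Langevin dynamics [GTC24]; see [HJL+26] for Markov chains. Single-qubit currents are the transport plans of the quantum Wasserstein distance [DMTL21]. Swapping two replicas inside a cluster is a standard device, used for Gibbs states in [KGK+14]. Lemma 4 is the birth-and-repair count of [PZC26] with a slightly better constant. Our contributions are the $\chi^2$ bound on the currents (Lemma 6) and its use for noncommutative annealing (Lemmas 7 and 8).

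**Open questions.** We do not prove a spectral gap, and our cost is polynomial in $1/\epsilon$ rather than $\log(1/\epsilon)$. Our result makes the sampling of measurement outcomes quantumly easy throughout the phase, but we do not show that this task is classically hard. For non-Pauli terms, we do not know whether $1/(sk)$ is optimal.

## 2 Technical overview

### 2.1 Preliminaries

We write $\operatorname{tr}$ for the trace divided by $2^n$, and represent states by their densities with respect to $\operatorname{tr}$. Thus
$$Z(\beta)=\operatorname{tr}e^{-\beta H},\qquad \rho_\beta=e^{-\beta H}/Z(\beta),\qquad\rho_0=I.$$
We use $\|O\|_p=(\operatorname{tr}|O|^p)^{1/p}$ and the operator norm $\|O\|$. For states, $\|\rho-\sigma\|_1$ is the usual trace-norm distance.

Let $\mathcal P_x$ be the three nonidentity Paulis on qubit $x$, and let $\mathcal P=\bigcup_x\mathcal P_x$. Let $E_x$ be the normalized partial trace over $x$, tensored with the identity, and put $E_{<x}=E_1\cdots E_{x-1}$. Then
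$$(1-E_x)O=\tfrac14\sum_{A\in\mathcal P_x}(O-AOA)=\tfrac14\sum_{A\in\mathcal P_x}[A,AO].\tag{1}$$

**Definition 2.1 (Long-range Hamiltonians).** A Hamiltonian $H=\sum_{a\in\mathcal A}H_a$ is *$(s,k)$-long-range* if each $H_a$ is Hermitian and acts on a nonempty set $\operatorname{supp}(a)$ of at most $k$ qubits, and
$$\max_x\sum_{a:\,x\in\operatorname{supp}(a)}\|H_a\|\le s .$$
It is *Pauli* if $H_a=c_aP_a$ for distinct Pauli strings $P_a$ with support $\operatorname{supp}(a)$ and $|c_a|\le J$. We set
$$\Lambda=\begin{cases}\max\{s,\sqrt{Jsk}\}&\text{for Pauli Hamiltonians},\\ sk&\text{otherwise},\end{cases}\qquad\qquad\lambda=18\beta\Lambda .$$

**Definition 2.2 (Quantum Glauber dynamics [CKG23]).** For $\beta>0$, put
$$f(t)=\Big(\frac{2}{\pi\beta^2}\Big)^{1/4}e^{-t^2/\beta^2},\qquad\gamma(\omega)=\min\{1,e^{-\beta\omega-1/2}\}.$$
For an operator $O$, let $O(t)=e^{iHt}Oe^{-iHt}$ and $\widehat O(\omega)=(2\pi)^{-1/2}\int f(t)e^{-i\omega t}O(t)\,dt$. The generator is
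$$\mathcal L_\beta(\sigma)=-i[H_{\rm coh},\sigma]+\sum_{A\in\mathcal P}\int\gamma(\omega)\Big(\widehat A(\omega)\sigma\widehat A(\omega)^\dagger-\tfrac12\{\widehat A(\omega)^\dagger\widehat A(\omega),\sigma\}\Big)d\omega,$$
where $H_{\rm coh}$ is the Hermitian coherent term that [CKG23] associate with this weight. One unit of time is a *sweep*.

**Fact 2.1 ([CKG23, Theorems I.1 and I.2]).** *We have $\mathcal L_\beta(\rho_\beta)=0$. If the jumps are rescaled so that $\|\sum_AA^\dagger A\|\le1$, then evolution for time $t\ge1$ can be implemented to diamond error $\epsilon$ with $\widetilde O(t\beta)$ Hamiltonian simulation time, $\widetilde O(t)$ block-encodings of the jumps, and $\widetilde O(t)$ other gates. The notation hides polylogarithmic factors, including in $1/\epsilon$.*

### 2.2 Annealing

Fix an integer $M$ and set $\beta_j=j\beta/M$. Start from the maximally mixed state. For $j=1,\dots,M$, evolve under $\mathcal L_{\beta_j}$ for an independent, exponentially distributed time of mean one. Averaging over these times, the output is
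$$\sigma_M=(1-\mathcal L_{\beta_M})^{-1}\cdots(1-\mathcal L_{\beta_1})^{-1}(I).$$

**Theorem 1 (Preparation throughout the infinite-temperature phase).** *Let $H$ be $(s,k)$-long-range and $0<\beta\le1/(18\Lambda)$. Then*
$$\|\sigma_M-\rho_\beta\|_1\le183\,\lambda\sqrt{n/M}.$$
*Hence $\rho_\beta$ can be prepared to error $\epsilon$ with $\widetilde O(\beta n^2/\epsilon^2)$ Hamiltonian simulation time and $\widetilde O(n^3/\epsilon^2)$ other gates. If $H$ is Pauli and acts on every qubit, the total gate count is $\widetilde O(n^3|\mathcal A|k/\epsilon^2)$.*

The argument of [PZC26] at $1/(sk)$, like that of [Ber26], bounds imaginary-time evolution in operator norm. Every connected cluster of terms contributes to such a bound, so each added term costs a factor of order $\beta sk$.

Annealing needs less. The dynamics only has to follow the direction $\rho'_\beta=\partial_\beta\rho_\beta$. We show that
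$$\beta\rho_\beta'=\sum_x(1-E_x)G_x,$$
and that the annealing error is controlled by traces such as $\operatorname{tr}(G_x\rho_\beta^{-1}G_x)$. A cluster of Pauli terms contributes to such a trace only when its product is proportional to the identity. These are the clusters that appear in the partition function, and they are summable up to $\beta\sim1/\Lambda$.

The following bound shows that the threshold in Theorem 1 has the right order. It is proved in Appendix A.

**Theorem 2 (Hardness at colder temperatures).** *There are universal constants $C,k_0$ with the following property. Fix $s,k\ge k_0$ and $\beta\ge C/\max\{s,\sqrt{sk}\}$. Suppose a quantum algorithm prepares $\rho_\beta$ to error $\epsilon$ in time $\operatorname{poly}(n,|\mathcal A|,1/\epsilon)$ for every $(s,k)$-long-range Pauli Hamiltonian with $J=1$. Then $\mathsf{NP}\subseteq\mathsf{BQP}$.*

### 2.3 Correlation decay

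The same currents describe the effect of switching off a set of terms. This gives the following.

**Theorem 3 (Decay of correlations between arbitrary regions).** *Let $H$ be $(s,k)$-long-range, on qubits placed in a metric space. Suppose every term has diameter at most $R$ and $\beta<1/(18\Lambda)$. Then the marginals of $\rho=\rho_\beta$ on any disjoint regions $X,Y$ satisfy*
$$\|\rho_{XY}-\rho_X\otimes\rho_Y\|_1\le244\,(|X|+|Y|)\,\lambda^{\operatorname{dist}(X,Y)/(4R)}.$$

## 3 Transport of the Gibbs state

In this section we construct the currents and bound them. We treat the derivative along any subset of the terms, since Section 5 needs this generality. Throughout, $\lambda\le1$.

Fix $\mathcal D\subseteq\mathcal A$ and $\theta\in(0,1]$. Let $H(\theta)$ be obtained from $H$ by multiplying the terms in $\mathcal D$ by $\theta$. In this section, $\rho$ and $Z$ denote the Gibbs state and partition function of $H(\theta)$.

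### 3.1 Cluster expansion

We index Taylor coefficients by multisets $p\in\mathbb N^{\mathcal A}$. Write $|p|=\sum_ap_a$ and $N(p)=\sum_{a\in\mathcal D}p_a$, and let $\operatorname{supp}(p)$ be the union of the supports of the terms in $p$.

A nonempty multiset is a *cluster* if the overlap graph of its terms is connected. Every multiset splits uniquely into clusters with disjoint supports, called its *components*. In the Pauli case, put $P^p=\prod_aP_a^{p_a}$ in some fixed order, and call $p$ *closed* if $P^p\propto I$.

Let $T_p$ be the part of $e^{-\beta H(\theta)}$ of multidegree $p$:
$$T_p=\theta^{N(p)}\frac{(-\beta)^{|p|}}{|p|!}\sum_{\text{orderings }(a_1,\dots,a_{|p|})\text{ of }p}H_{a_1}\cdots H_{a_{|p|}}.$$
The operator $T_p$ is Hermitian and acts on $\operatorname{supp}(p)$. In the Pauli case it is a multiple of $P^p$. Counting orderings gives
$$\|T_p\|\le\theta^{N(p)}w_\beta(p),\qquad w_\beta(p):=\prod_a\frac{(\beta\|H_a\|)^{p_a}}{p_a!}.\tag{2}$$
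Counting shuffles gives $T_{p+p'}=T_pT_{p'}$ whenever the two supports are disjoint. By (2), all the Taylor expansions below converge absolutely at finite $n$.

For a cluster $g$, let $H_{\setminus g}$ be the sum of the terms of $H(\theta)$ that avoid $\operatorname{supp}(g)$, and put $Z_{\setminus g}=\operatorname{tr}e^{-\beta H_{\setminus g}}$. The sum of $T_p$ over all $p$ avoiding $\operatorname{supp}(g)$ equals $e^{-\beta H_{\setminus g}}$.

Let $\mathcal C_x$ be the set of clusters whose support contains $x$. In the Pauli case, we include only closed clusters in $\mathcal C_x$.

**Lemma 4 (Counting closed clusters).** *If $H$ is Pauli and $z=22/(75\Lambda)$, then*
$$\sum_{g\in\mathcal C_x}\prod_a(z|c_a|)^{g_a}\le\frac4{15}.$$

*Proof.* Call a sequence of terms $(b_1,\dots,b_\ell)$ a *loop* if $P_{b_1}\cdots P_{b_\ell}\propto I$ and the following holds for each $1\le j<\ell$. The product $P_{b_1}\cdots P_{b_j}$ is not proportional to $I$, and $b_{j+1}$ acts on the first qubit of its support. Every loop has length $\ell\ge2$.

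Given $b_1$ and $\ell$, each of $b_2,\dots,b_{\ell-1}$ acts on a qubit determined by the earlier entries. The last entry is determined completely, because the Pauli strings are distinct. Hence the sum of $\prod_{j\ge2}|c_{b_j}|$ over these loops is at most $s^{\ell-2}J$.

A closed multiset contains a loop starting at any of its terms. Indeed, as long as the partial product is nontrivial, the unused terms multiply to it up to a phase, so one of them acts on its first qubit. Removing the loop leaves a closed multiset.

Now take $g\in\mathcal C_x$ and remove a loop starting at a term acting on $x$. If terms remain, connectivity supplies one that overlaps a removed term. Remove a loop starting there, attach it to that removed term, and repeat. This represents $g$ by a rooted tree of loops, in which each entry carries an ordered list of child loops whose first terms overlap it. The tree determines $g$. It therefore suffices to bound the total weight of all such trees, where each entry $b$ has weight $z|c_b|$.

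Let $F_d$ be the maximum, over entries, of the total weight of all choices of at most $d$ generations of descendants. Then $F_0=1$. Suppose $F_d\le15/11$, so that $z\Lambda F_d\le2/5$. The terms overlapping a given entry have total strength at most $sk$. So one child loop, together with its descendants, has total weight at most
$$\sum_{\ell\ge2}sk\cdot s^{\ell-2}J\,(zF_d)^\ell\le\sum_{\ell\ge2}(2/5)^\ell=\frac4{15}.$$
Summing over lists of children gives $F_{d+1}\le(1-4/15)^{-1}=15/11$. The root loop obeys the displayed bound with $s$ in place of $sk$. Letting $d\to\infty$ proves the claim. ∎

**Lemma 5 (Weighted cluster sum).** *For every qubit $x$ and every $m\ge1$,*
$$\sum_{g\in\mathcal C_x:\,|g|=m}w_{5\beta}(g)\Big(\frac{Z_{\setminus g}}{Z}\Big)^3\le(0.95\,\lambda)^m.$$

*Proof.* Note that $0.95\lambda=17.1\,\beta\Lambda$.

In the Pauli case, $H_{\setminus g}$ is the average of $H(\theta)$ over conjugation by the Pauli strings on $\operatorname{supp}(g)$. Convexity of $O\mapsto\operatorname{tr}e^O$ gives $Z_{\setminus g}\le Z$. By Lemma 4, the sum is at most $(5\beta/z)^m$, and $5/z=375\Lambda/22<17.1\Lambda$.

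In the general case, $\|H(\theta)-H_{\setminus g}\|\le skm$, so $(Z_{\setminus g}/Z)^3\le e^{3\beta skm}\le e^{m/6}$. The sum of $w_1(g)$ over our clusters equals $1/m!$ times the sum of $\prod_i\|H_{a_i}\|$ over connected $m$-tuples covering $x$. Each such tuple has a spanning tree rooted at a term acting on $x$, and there are $m^{m-1}$ rooted labeled trees. Summing from the leaves gives
$$\sum_gw_1(g)\le\frac{m^{m-1}}{m!}\,s(sk)^{m-1}\le(esk)^m.$$
The claim follows because $5e^{7/6}<17.1$. ∎

### 3.2 Single-qubit currents

**Lemma 6 (Currents).** *For each qubit $x$, let $m_x$ be a lower bound on $|g|$ over all clusters $g$ with $x\in\operatorname{supp}(g)$ and $N(g)\ge2$. There are Hermitian operators $G_x$ such that*
$$\partial_\theta\rho=\sum_x(1-E_x)G_x\tag{3}$$
*and, for every $A\in\mathcal P_x\cup\{I\}$,*
$$\operatorname{tr}(G_xA\rho^{-1}AG_x)\le61^2\lambda^{m_x}.\tag{4}$$
*In particular, $\|G_x\|_1\le61\,\lambda^{m_x/2}$.*

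*Proof.* **Two replicas.** Since $\theta\,\partial_\theta T_p=N(p)T_p$, the quotient rule gives
$$\theta Z^2\partial_\theta\rho=\sum_{p,q}\big(N(p)-N(q)\big)\,T_p\operatorname{tr}T_q.$$
The factor $N(p)-N(q)$ is a sum over the components $g$ of $p+q$. The component $g$ contributes $N(u)-N(v)$, where $u$ and $v$ are the parts of $p$ and $q$ in $g$. The remaining parts are arbitrary multisets avoiding $\operatorname{supp}(g)$. Summing over them gives
$$\theta Z^2\partial_\theta\rho=\sum_{\text{clusters }g}\ \sum_{u+v=g}\big(N(u)-N(v)\big)\,T_u\operatorname{tr}(T_v)\,e^{-\beta H_{\setminus g}}Z_{\setminus g}.\tag{5}$$

If $T_u$ is replaced by $\operatorname{tr}T_u$, the inner sum vanishes, because it is antisymmetric in $u$ and $v$. We may therefore replace $T_u$ in (5) by
$$T_u-\operatorname{tr}T_u=\sum_{x\in\operatorname{supp}(g)}(1-E_x)E_{<x}T_u,$$
where the equality is a telescoping sum. The factor $e^{-\beta H_{\setminus g}}$ acts trivially on $x$, so it can be moved inside $1-E_x$.

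Expanding $e^{-\beta H_{\setminus g}}Z_{\setminus g}$ again proves (3) with
$$G_x=\frac1{\theta Z^2}\sum_{p,q}\Phi_x(p,q),\qquad\Phi_x(p,q)=\big(N(u)-N(v)\big)(E_{<x}T_u)\,T_{p-u}\operatorname{tr}T_q.$$
Here $u$ and $v$ are the parts of $p$ and $q$ in the component of $p+q$ that covers $x$. If there is no such component, $\Phi_x(p,q)=0$. The following properties are immediate from this formula.

1. $\Phi_x(p,q)$ is Hermitian, acts on $\operatorname{supp}(p)$, and has norm at most $N(p+q)\,\theta^{N(p+q)}w_\beta(p)w_\beta(q)$.
2. If $p''+q''$ avoids $\operatorname{supp}(p+q)\cup\{x\}$, then $\Phi_x(p+p'',q+q'')=\Phi_x(p,q)\,T_{p''}\operatorname{tr}T_{q''}$.
3. In the Pauli case, $\Phi_x(p,q)$ is a multiple of $P^p$, and it vanishes unless $q$ is closed.

**Five replicas.** Using $\rho^{-1}=Z\sum_r(-1)^{|r|}T_r$, we obtain
$$\operatorname{tr}(G_xA\rho^{-1}AG_x)=\frac1{\theta^2Z^3}\sum_{p,q,r,p',q'}(-1)^{|r|}\operatorname{tr}\big(\Phi_x(p,q)\,AT_rA\,\Phi_x(p',q')\big).$$
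In a nonzero summand, $p+q+r+p'+q'$ has a component $g$ covering $x$. Split each of the five multisets into its part in $g$ and its part outside $g$. By property 2, the trace factorizes over $\operatorname{supp}(g)$ and its complement. The outside parts sum to
$$\operatorname{tr}\big(e^{-\beta H_{\setminus g}}e^{\beta H_{\setminus g}}e^{-\beta H_{\setminus g}}\big)\,Z_{\setminus g}^2=Z_{\setminus g}^3.$$
Consequently,
$$\operatorname{tr}(G_xA\rho^{-1}AG_x)=\frac1{\theta^2}\sum_{\substack{\text{clusters }g\\x\in\operatorname{supp}(g)}}\Big(\frac{Z_{\setminus g}}Z\Big)^3\sum_{p+q+r+p'+q'=g}(-1)^{|r|}\operatorname{tr}\big(\Phi_x(p,q)\,AT_rA\,\Phi_x(p',q')\big).$$

A nonzero summand has $N(p+q)\ge1$ and $N(p'+q')\ge1$. Hence $N(g)\ge2$, so $|g|\ge m_x$ and $\theta^{N(g)-2}\le1$. In the Pauli case, property 3 and $AP^rA=\pm P^r$ show that $q$, $q'$ and $p+r+p'$ are all closed. Thus only clusters $g\in\mathcal C_x$ contribute.

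We also have $N(p+q)N(p'+q')\le|g|^2/4$, and the multinomial theorem gives
$$\sum_{p+q+r+p'+q'=g}w_\beta(p)w_\beta(q)w_\beta(r)w_\beta(p')w_\beta(q')=w_{5\beta}(g).$$
Property 1, the bound (2) and Lemma 5 now yield
$$\operatorname{tr}(G_xA\rho^{-1}AG_x)\le\frac14\sum_{m\ge m_x}m^2(0.95\lambda)^m\le\frac{\lambda^{m_x}}4\cdot\frac{0.95\cdot1.95}{0.05^3}=3705\,\lambda^{m_x}.$$
This proves (4). Finally, $\|G_x\|_1\le\|\rho^{1/2}\|_2\|\rho^{-1/2}G_x\|_2$ and $\|\rho^{1/2}\|_2=1$. ∎

## 4 Quantum preparation of Gibbs states

We now prove Theorem 1. The first step bounds the motion of the Gibbs state by the dissipation of the dynamics. The second step shows that the total dissipation along the schedule is bounded.

### 4.1 Dissipation

For Hermitian $O$, define
$$\Gamma_\beta(O)=\sum_{A\in\mathcal P}\int\gamma(\omega)\,\big\|[\widehat A(\omega),O]\rho_\beta^{1/2}\big\|_2^2\,d\omega.$$
Expanding the generator gives Lindblad's dissipation identity [Lin76],
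$$\mathcal L_\beta^\dagger(O^2)-\{O,\mathcal L_\beta^\dagger O\}=\sum_A\int\gamma(\omega)\,[\widehat A(\omega),O]^\dagger[\widehat A(\omega),O]\,d\omega.$$
Since $\rho_\beta$ is stationary, it follows that
$$\Gamma_\beta(O)=-\operatorname{tr}\big(\rho_\beta\{O,\mathcal L_\beta^\dagger O\}\big).\tag{6}$$

**Lemma 7 (Speed of the Gibbs path).** *Put $K=61\cdot18\,\Lambda\sqrt n$. For $0<\beta\le1/(18\Lambda)$ and Hermitian $O$ with $\|O\|\le1$,*
$$|\operatorname{tr}(O\rho'_\beta)|\le K\sqrt{\Gamma_\beta(O)},\qquad|\operatorname{tr}(O^2\rho'_\beta)|\le2K\sqrt{\Gamma_\beta(O)},\qquad\|\rho''_\beta\|_1\le2K^2.$$

*Proof.* Write $\rho=\rho_\beta$. Apply Lemma 6 with $\mathcal D=\mathcal A$, $\theta=1$ and $m_x=2$, so that $\partial_\theta\rho=\beta\rho'$. For $A\in\mathcal P_x$, put $B_A=AG_x/4$. By (1), (3) and (4),
$$\beta\rho'=\sum_{A\in\mathcal P}[A,B_A],\qquad\max\big\{\|\rho^{-1/2}B_A\|_2^2,\ \|B_A\rho^{-1/2}\|_2^2\big\}\le\frac{\beta^2K^2}{16n}.\tag{7}$$

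The operator $\rho'$ commutes with $H$, so $\beta\rho'=\sum_A[A(t),B_A(t)]$ for every real $t$. Average this against the probability density $f(t)^2$ and apply Parseval's identity. With $W_A(\omega)=\widehat B_A(-\omega)$, we get
$$\beta\rho'=\sum_A\int[\widehat A(\omega),W_A(\omega)]\,d\omega.\tag{8}$$

We next bound $W_A$. Work in an eigenbasis of $H$, with energies $\varepsilon_i$ and Gibbs densities $\rho_i$. Then $|W_A(\omega)_{ij}|^2$ equals $|(B_A)_{ij}|^2$ times the Gaussian density in $\omega$ with mean $\varepsilon_j-\varepsilon_i$ and variance $\beta^{-2}$. Since $1/\gamma(\omega)\le1+e^{\beta\omega+1/2}$, this Gaussian satisfies
$$\mathbb E\,\frac1{\gamma(\omega)}\le1+e\,\frac{\rho_i}{\rho_j},\qquad\mathbb E\,\frac1{\gamma(-\omega)}\le1+e\,\frac{\rho_j}{\rho_i}.$$
Multiply the first bound by $|(B_A)_{ij}|^2/\rho_i$ and the second by $|(B_A)_{ij}|^2/\rho_j$. Sum over $i$, $j$ and $A$, using (7) and $3(1+e)<16$. This gives
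$$\sum_A\int\frac{\|\rho^{-1/2}W_A(\omega)\|_2^2}{\gamma(\omega)}\,d\omega\le\beta^2K^2,\qquad\sum_A\int\frac{\|W_A(\omega)\rho^{-1/2}\|_2^2}{\gamma(-\omega)}\,d\omega\le\beta^2K^2.\tag{9}$$

Put $C_A(\omega)=[\widehat A(\omega),O]$. By (8),
$$\beta\operatorname{tr}(O\rho')=-\sum_A\int\operatorname{tr}(C_AW_A)\,d\omega,\qquad\beta\operatorname{tr}(O^2\rho')=-\sum_A\int\operatorname{tr}\big((OC_A+C_AO)W_A\big)\,d\omega.$$
Both $|\operatorname{tr}(C_AW_A)|$ and $|\operatorname{tr}(OC_AW_A)|$ are at most $\|C_A\rho^{1/2}\|_2\|\rho^{-1/2}W_A\|_2$. For the remaining term, we use $C_A(\omega)^\dagger=-C_A(-\omega)$ to obtain
$$|\operatorname{tr}(C_A(\omega)\,O\,W_A(\omega))|\le\|C_A(-\omega)\rho^{1/2}\|_2\,\|W_A(\omega)\rho^{-1/2}\|_2.$$
Cauchy–Schwarz and (9) prove the first two claims.

For the third claim, let $v$ be the variance of $H$ in $\rho$. Then $\rho''=((H-\langle H\rangle)^2-v)\rho$, so $\|\rho''\|_1\le2v$. Since $\|H-E_xH\|\le2s$, Lemma 6 gives
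$$\beta v=-\beta\operatorname{tr}(H\rho')=-\sum_x\operatorname{tr}\big((H-E_xH)G_x\big)\le2sn\cdot61\lambda\le\beta K^2.\qquad∎$$

### 4.2 Annealing procedure

**Lemma 8 (Annealing without a gap).** *Suppose the three bounds of Lemma 7 hold, with some constant $K$, at every inverse temperature in $(0,\beta]$. Then $\|\sigma_M-\rho_\beta\|_1\le3\eta$, where $\eta=\beta K/\sqrt M$.*

*Proof.* We may assume $\eta\le2/3$, since the distance is at most $2$. Write $\rho_j=\rho_{\beta_j}$, $\mathcal L_j=\mathcal L_{\beta_j}$ and $\delta=\beta/M$.

Fix a Hermitian $O$ with $\|O\|\le1$, and evolve it backwards by
$$O_M=O,\qquad O_{j-1}=(1-\mathcal L_j^\dagger)^{-1}O_j.$$
Each resolvent is a mixture of unital completely positive maps. Hence every $O_j$ is Hermitian with norm at most one. We have $\operatorname{tr}(\sigma_MO)=\operatorname{tr}(\rho_0O_0)$, and stationarity gives $\operatorname{tr}(\rho_jO_j)=\operatorname{tr}(\rho_jO_{j-1})$. Therefore
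$$\operatorname{tr}\big((\rho_M-\sigma_M)O\big)=\sum_{j=1}^M\operatorname{tr}\big((\rho_j-\rho_{j-1})O_{j-1}\big).\tag{10}$$

Let $\Gamma_j=\Gamma_{\beta_j}(O_{j-1})$ and $Q=\sum_j\Gamma_j$. Taylor's theorem gives $\|\rho_j-\rho_{j-1}-\delta\rho'_{\beta_j}\|_1\le\delta^2K^2$. The assumed bounds and Cauchy–Schwarz then give
$$\sum_j\big|\operatorname{tr}((\rho_j-\rho_{j-1})O_{j-1})\big|\le\eta\sqrt Q+\eta^2,\qquad\sum_j\big|\operatorname{tr}((\rho_j-\rho_{j-1})O_{j-1}^2)\big|\le2\eta\sqrt Q+\eta^2.\tag{11}$$

It remains to bound $Q$. Squaring $O_j=O_{j-1}-\mathcal L_j^\dagger O_{j-1}$ and using (6), we find
$$\operatorname{tr}(\rho_jO_j^2)=\operatorname{tr}(\rho_jO_{j-1}^2)+\Gamma_j+\operatorname{tr}\big(\rho_j(\mathcal L_j^\dagger O_{j-1})^2\big).$$
The last term is nonnegative, so
$$\Gamma_j\le\operatorname{tr}(\rho_jO_j^2)-\operatorname{tr}(\rho_{j-1}O_{j-1}^2)-\operatorname{tr}\big((\rho_j-\rho_{j-1})O_{j-1}^2\big).$$
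Summing over $j$ and applying (11) gives $Q\le1+2\eta\sqrt Q+\eta^2$. Thus $\sqrt Q\le\eta+\sqrt{1+2\eta^2}\le7/3$. By (10) and (11), $|\operatorname{tr}((\rho_M-\sigma_M)O)|\le3\eta$. Maximizing over $O$ completes the proof. ∎

*Proof of Theorem 1.* Lemmas 7 and 8 give the error bound, since $3\beta K=183\lambda\sqrt n$. So $M=O(n/\epsilon^2)$ steps suffice for error $\epsilon/3$.

Cap each random time at $\log(6M/\epsilon)$. This changes the procedure with probability at most $\epsilon/6$, and the output by at most $\epsilon/3$ in trace norm. Evolution under $\mathcal L_j$ for time $t$ equals evolution for time $t'=\max\{1,3nt\}$ with the jumps $\sqrt{t/t'}\,A$. These jumps satisfy the normalization in Fact 2.1. Implement each step to error $\epsilon/(3M)$. In total this uses $\widetilde O(\beta nM)$ Hamiltonian simulation time and $\widetilde O(nM)$ block-encodings of the jumps, each costing $\widetilde O(n)$ gates.

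A Pauli Hamiltonian has a block-encoding with normalization $\sum_a|c_a|\le sn$ that uses $\widetilde O(|\mathcal A|k)$ gates. Since $\beta s\le1$, simulating it for time $\widetilde O(\beta)$ takes $\widetilde O(n)$ calls to this encoding [LC19]. The total is $\widetilde O(n^2M|\mathcal A|k)$ gates, as claimed. ∎

## 5 Decay of correlations

We first bound the effect of deleting terms on an arbitrary region.

**Corollary 9 (Deleting interactions).** *Let $\lambda\le1$, and let $\widetilde\rho$ be the Gibbs state obtained by deleting the terms in $\mathcal D$. With $m_x$ as in Lemma 6, every region $S$ satisfies*
$$\|\rho_S-\widetilde\rho_S\|_1\le122\sum_{x\in S}\lambda^{m_x/2}.$$

*Proof.* Let $O$ act on $S$ with $\|O\|\le1$. By (3), the derivative of its expectation in $\theta$ is $\sum_x\operatorname{tr}((O-E_xO)G_x)$. The terms with $x\notin S$ vanish, and each other term is at most $2\|G_x\|_1$ in absolute value. Integrate over $\theta\in(0,1]$. ∎

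*Proof of Theorem 3.* Put $d=\operatorname{dist}(X,Y)$ and $U=\{y:\operatorname{dist}(y,X)\le d/2\}$. Let $\mathcal D$ consist of the terms that meet both $U$ and its complement. Deleting them decouples $U\supseteq X$ from its complement, which contains $Y$. Hence $\widetilde\rho_{XY}=\widetilde\rho_X\otimes\widetilde\rho_Y$.

For every $x\in X\cup Y$, each term in $\mathcal D$ contains a qubit at distance at least $d/2$ from $x$. A cluster of size $m$ has diameter at most $mR$, so we may take $m_x=d/(2R)$. Apply Corollary 9 to $X\cup Y$, to $X$ and to $Y$. The triangle inequality gives the result. ∎

## A Upper bound on the preparation threshold

We prove Theorem 2, which is included to show that Theorem 1 is tight. Hardness at the scale $1/s$ is a classical phenomenon [SS14], and we give a short direct argument. At the scale $1/\sqrt{sk}$, we use the row-and-column construction of [PZC26, Appendix A] on a graph that encodes a formula. See [HS26] for related work on the complexity of redundancy-free Hamiltonians.

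**Fact A.1.** *There are constants $\delta_1,\delta_2\in(0,1)$ for which the following problems are $\mathsf{NP}$-hard.*

1. *[AK00] Estimate the maximum cut of a graph $(V,E)$ of maximum degree three to additive error $\delta_1|V|$.*
2. *[Fei98] Consider 3CNF formulas in which each clause has three distinct variables and each variable occurs in five clauses. Distinguish satisfiable formulas from "far" formulas, for which every assignment violates at least a $\delta_2$ fraction of the clauses.*

Given such a formula, form a graph with the following cliques, called *blocks*. Each variable gives a block of two vertices, one for each value. Each clause gives a block of three vertices, one for each literal. Join each literal to the value that falsifies it.

The graph has maximum degree six, and any two blocks are joined by at most one edge. Let $L$ be the number of blocks. There are $5L/8$ clauses and at most $3L$ vertices. A satisfying assignment gives an independent set of size $L$.

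**Lemma 10 (Rounding a quantum state).** *Let $Q_v$ be Hermitian unitaries that anticommute on the edges of this graph and commute otherwise. If the formula is far, then every unit vector $\psi$ satisfies*
$$\sum_v\langle Q_v\rangle_\psi^2\le(1-\kappa)L,\qquad\kappa=\delta_2/576.$$

*Proof.* For each block $B$, write $(\langle Q_v\rangle_\psi)_{v\in B}=r_B(y_v)_{v\in B}$, where $r_B\ge0$ and $\sum_{v\in B}y_v^2=1$. Then $U_B=\sum_{v\in B}y_vQ_v$ is a Hermitian unitary with expectation $r_B$. Hence $r_B\le1$ and $\|(U_B-I)\psi\|^2=2(1-r_B)$.

In each block, select a vertex with $y_v^2\ge1/3$. The selected values define an assignment. If this assignment violates a clause $B$, then the selected literal $v\in B$ is adjacent to the selected value $v'$ in some block $B'$. This is the only edge between the two blocks, so $[U_B,U_{B'}]=2y_vy_{v'}Q_vQ_{v'}$. Therefore
$$\tfrac23\le\big\|[U_B-I,U_{B'}-I]\psi\big\|\le2\|(U_B-I)\psi\|+2\|(U_{B'}-I)\psi\|.$$
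One of the two norms on the right is at least $1/6$, and that block has $1-r^2\ge1-r\ge1/72$. Each block is charged by at most five clauses. Thus $\sum_B(1-r_B^2)\ge\delta_2(5L/8)/360=\kappa L$. ∎

*Proof of Theorem 2.* The Hamiltonian family is closed under scaling down, so the assumed algorithm prepares $\rho_b$ for every $b\le\beta$. We have $\log Z(b)=-\int_0^b\langle H\rangle_{b'}\,db'$, and the integrand is $\|H\|^2$-Lipschitz. Measuring energies on a polynomial-size grid therefore estimates $\log Z(b)$ to additive error one in quantum polynomial time. It suffices to show that this estimation problem is $\mathsf{NP}$-hard at some $b=O(1/s)$ and at some $b=O(1/\sqrt{sk})$.

**The scale $1/s$.** Take a graph of maximum degree three and put $r=\lfloor s/3\rfloor$. Replace each vertex by $r$ qubits and set
$$H=\sum_{uv\in E}\sum_{i,j\le r}Z_{u,i}Z_{v,j}.$$
The energy is multilinear in the vertex magnetizations, so its minimum is $r^2(|E|-2\,\mathrm{maxcut})$. Hence $\log Z(b)$ is within $r|V|\log2$ of $br^2(2\,\mathrm{maxcut}-|E|)$. At $b=1/(\delta_1r)$, our estimate determines the maximum cut to within $\delta_1|V|$.

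**The scale $1/\sqrt{sk}$.** Take the graph of a formula and orient its edges arbitrarily. Put $r=\lfloor s/2\rfloor$, $\ell=\lfloor(k-1)/6\rfloor$ and $m=r\ell=\Theta(sk)$. Place an $\ell\times\ell$ grid of qubits on each edge. For each vertex $v$, each $i\le\ell$ and each $j\le r$, define the Pauli string $P_{v,i,j}$ as the product of

- $Z$ on a private qubit of its own;
- $X$ on row $i$ of the grid on each edge leaving $v$;
- $Z$ on column $i$ of the grid on each edge entering $v$.

Set $H=-\sum_{v,i,j}P_{v,i,j}$. Its locality is at most $6\ell+1\le k$ and its strength is at most $2r\le s$. Two terms anticommute exactly when their vertices are adjacent. Let $b=t/\sqrt m$, for a constant $t$ chosen below.

Suppose the formula is satisfiable, and fix an independent set of size $L$. Averaging over conjugation by $X$ on the private qubits of all other vertices removes their terms. The remaining $mL$ terms commute and are independent. Convexity of $O\mapsto\operatorname{tr}e^O$ gives
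$$\log Z(b)\ge mL\log\cosh b\ge\frac{t^2L}2\Big(1-\frac{b^2}6\Big).\tag{12}$$

Now suppose the formula is far. Put $Q_v=P_{v,1,1}$ and $S_v=Q_v\sum_{i,j}P_{v,i,j}$. The operators $S_v$ are Hermitian and commute with every term, and $-H=\sum_vS_vQ_v$. Apply Lemma 10 on each joint eigenspace of the $S_v$, followed by Cauchy–Schwarz and the arithmetic–geometric mean inequality. With $\alpha=1-\kappa/2$, this gives
$$-bH\le b\sqrt{(1-\kappa)L\sum\nolimits_vS_v^2}\le\frac{t^2(1-\kappa)L}{2\alpha}+\frac{\alpha}{2m}\sum_vS_v^2.$$

Because of the private qubits, the operators $Q_vP_{v,i,j}$ with $(i,j)\ne(1,1)$ are independent uniform signs under $\operatorname{tr}$. So the $S_v^2$ are independent, and each is distributed as the square of a sum of $m$ uniform signs. For a standard Gaussian $\zeta$,
$$\operatorname{tr}e^{\alpha S_v^2/(2m)}=\mathbb E\cosh^m\!\big(\zeta\sqrt{\alpha/m}\big)\le\mathbb E\,e^{\alpha\zeta^2/2}=\sqrt{2/\kappa}.$$
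Since $(1-\kappa)/\alpha\le1-\kappa/2$, we conclude that
$$\log Z(b)\le\frac{t^2L}2\Big(1-\frac\kappa2\Big)+\frac{3L}2\log\frac2\kappa.\tag{13}$$

Choose $t$ so that $t^2\kappa/8\ge\frac32\log(2/\kappa)+3$. Then choose $k_0$ large enough that $b^2/6\le\kappa/4$. The bounds (12) and (13) differ by at least $3L$, so an estimate to additive error one distinguishes the two cases. ∎
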